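\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\stab}{Stab}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\Z}{\mathbb Z}

\title{A Grushko inequality for small splittings,\\ and strong accessibility without chain conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We attach to every finitely presented group a nonnegative integer which plays the role of rank for splittings over small subgroups. Its values at the vertex groups of a splitting sum to at most its value at the whole group, and it vanishes only on graphs of small groups. Consequently, a group presented with $N$ relators of length three has at most $2N$ conjugacy classes of maximal subgroups which are not small and have no nontrivial action on a tree with small edge stabilizers.

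We also remove the ascending chain condition from Louder and Touikan's theorem on slender JSJ hierarchies. As a corollary, every finitely presented linear group in characteristic zero has a subgroup of finite index whose slender JSJ hierarchy is finite.
\end{abstract}

\section{Introduction}

Grushko's theorem says that rank is additive over free products. Two things follow: a finitely generated group has boundedly many freely indecomposable factors, and the process of passing to free factors stops. For finitely presented groups there are bounds on the size of one reduced splitting over finite subgroups \cite{Du}, and over small subgroups \cite{BF}. These bounds do not control what happens when a vertex group is split again, because the old edge groups need not be elliptic in the new splitting.

Repeated splitting produces a hierarchy, and the two consequences of Grushko's theorem become two questions. Is the number of pieces bounded? Can the indecomposable pieces be reached in finitely many steps? The second is the question of \emph{strong accessibility}.

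Earlier approaches count triangles in a simply connected complex, following Dunwoody \cite{Du} and Delzant \cite{De}. Delzant and Potyagailo \cite{DP} dealt with a vertex whose stabilizer is not elliptic by sending it to an end of the tree. Louder and Touikan \cite{LT} found a gap in their termination argument, and proved strong accessibility over slender subgroups under two hypotheses; Hill \cite{Hi} gives a detailed account. The first hypothesis excludes dihedral actions, which fix no end. The second is an ascending chain condition on subgroups of edge groups. The triangle count in \cite{LT} already uses the first hypothesis, and does not cover general small edge groups.

We answer the first question for all finitely presented groups and all small edge groups. The method is to count pentagons instead of triangles, and to send vertices to intervals instead of points. A pentagon survives in at most one vertex group, because a cycle of odd length has no two-coloring.

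For the second question we show that the chain condition of \cite{LT} is unnecessary. We do not prove that the height is finite when dihedral actions occur. In that case our results bound the number of pieces, but reach them by a hierarchy which might be transfinite.

\section{Definitions and results}

We call a group \emph{small} when it has no free subgroup of rank two, and \emph{slender} when each of its subgroups is finitely generated. Actions on trees are simplicial and without inversions, and are \emph{nontrivial} if no vertex is fixed. Write $\hat T=T\cup\partial T$. A small group acting on $T$ fixes a point of $\hat T$ or preserves a line \cite{PV}. A slender group which fixes no vertex preserves a unique line, its \emph{axis}, and contains a translation of it \cite{DS}.

As in \cite{LT}, a \emph{hierarchy} is a rooted tree of groups in which the children of a nonterminal group are the vertex groups of a nontrivial splitting of it. It is \emph{slender} if all edge groups are slender.

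\begin{definition}[Admissible class]
A nonempty class $\A$ of small groups is \emph{admissible} if it is closed under isomorphism, subgroups, and overgroups of index two. An \emph{$\A$--tree} is a tree with a group action whose edge stabilizers lie in $\A$.
\end{definition}

The virtually cyclic groups, the slender groups and the small groups each form an admissible class.

\begin{definition}[Atoms]
A group is \emph{indecomposable over $\A$} if it is not in $\A$ and has no nontrivial action on an $\A$--tree. An \emph{atom} of $G$ is a maximal indecomposable subgroup.
\end{definition}

\begin{definition}[Orientable tree]
A $G$--tree is \emph{orientable} if no line is both translated by one element of $G$ and reversed by another.
\end{definition}

If edge stabilizers are slender then so is the stabilizer of any line. Thus, when no slender subgroup of $G$ maps onto the infinite dihedral group $D_\infty$, every $G$--tree with slender edge stabilizers is orientable.

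\subsection*{Results}

\begin{theorem}[Main theorem]\label{main}
For each admissible class $\A$ there is a group invariant $c$, with values in $\{0,1,2,\dots,\infty\}$, having the following properties.
\begin{enumerate}
\item If $G$ has a presentation with $N$ relators, each of length at most three, then $c(G)\le 2N$.
\item $c(G)=0$ if and only if $G$ acts on a tree with vertex stabilizers in $\A$.
\item If $G$ acts on an $\A$--tree $T$, then
\[\sum_{w\in T^0/G}c(G_w)\le c(G).\]
\end{enumerate}
\end{theorem}

Every finitely presented group has a presentation as in (1). Since (3) makes no reference to earlier edge groups, it can be iterated.

\begin{corollary}
Let $G$ be as in Theorem~\ref{main}(1). At each level of any hierarchy of $G$ over $\A$, all but at most $2N$ of the groups are graphs of groups in $\A$. If $G\cong G*_CB$ with $C\in\A$, then $B$ is a graph of groups in $\A$.
\end{corollary}

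The inequality also survives passage to limits. This gives an analogue of the Grushko decomposition for small splittings.

\begin{theorem}[Finitely many atoms]\label{atoms}
Let $\A$ be the class of small groups, or any admissible class closed under directed unions. Every indecomposable subgroup of a group $G$ lies in a unique atom. If $c(G)<\infty$, then representatives $A_i$ of the conjugacy classes of atoms satisfy
\[c(A_i)\ge1\qquad\text{and}\qquad\sum_i c(A_i)\le c(G).\]
In particular, a group as in Theorem~\ref{main}(1) has at most $2N$ conjugacy classes of atoms.
\end{theorem}

Free products of copies of one finitely presented indecomposable group show that a linear bound is the best possible. Our result on height is the following.

\begin{theorem}[Finite height]\label{height}
Let $H$ be finitely presented and let $\E$ be a collection of subgroups of $H$. Suppose that every finitely generated subgroup which is neither slender nor in $\E$ acts nontrivially on an orientable tree with slender edge stabilizers. Then $H$ has a finite slender hierarchy whose terminal groups are slender or in $\E$.
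\end{theorem}

Given a slender hierarchy $\HH$ of $H$ whose trees are orientable, one can take for $\E$ the subgroups which are elliptic at every level of $\HH$. This is the situation of \cite[Theorem~2.5]{LT} with the chain condition deleted. Orientability is slightly stronger than the hypothesis made there, which restricts only subgroups of edge groups. The next statement is \cite[Corollary~2.6]{LT}, again with the chain condition deleted.

\begin{corollary}\label{jsj}
If $H$ is finitely presented and no slender subgroup of $H$ maps onto $D_\infty$, then the slender JSJ hierarchy of $H$ is finite.
\end{corollary}

Louder and Touikan treat finitely presented subgroups of $\mathrm{SL}_n(\Z)$, where ascending chains of slender subgroups stabilize. Such chains need not stabilize in $\mathrm{GL}_2(\mathbb Q)$, but this no longer matters.

\begin{corollary}\label{linear}
Every finitely presented linear group in characteristic zero has a subgroup of finite index whose slender JSJ hierarchy is finite.
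\end{corollary}

\section{Pentagon complexes}

Fix an admissible class $\A$. Maps of simplicial graphs send each edge to an edge or a vertex.

\begin{definition}
A \emph{frame} for $G$ is a connected simplicial $G$--graph with vertex stabilizers in $\A$, together with an invariant orientation of its edges such that
\begin{itemize}
\item at most two edges leave each vertex, and
\item directed paths have bounded length.
\end{itemize}
The heads of the edges leaving $x$ are the \emph{parents} of $x$. The \emph{height} of $x$ is the greatest length of a directed path starting at $x$.

A \emph{pentagon complex} for $G$ is a simply connected complex obtained from a frame of girth at least five by equivariantly attaching a free $G$--set of pentagons along embedded $5$--cycles. Let $c(G)$ be the least number of orbits of pentagons in such a complex, or $\infty$ if there is none with finitely many orbits.
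\end{definition}

Frames are not required to be cocompact.

\subsection*{Folding}

The orientation allows us to remove short cycles equivariantly and at no cost.

\begin{lemma}\label{fold}
For every frame $\Gamma$ there is a frame $\Gamma'$ of girth at least five and an equivariant map $\varphi\colon\Gamma\to\Gamma'$ which is surjective on fundamental groups.
\end{lemma}

\begin{proof}
Let $\Gamma_h$ be the subgraph spanned by the vertices of height at most $h$. We construct graphs $\Delta_0\subset\Delta_1\subset\cdots$ of girth at least five and maps $\varphi\colon\Gamma_h\to\Delta_h$. Begin with $\Delta_0=\Gamma_0$, which has no edges.

Let $x$ have height $h+1$, and let $a,b$ be the images of its parents, possibly equal. Measuring distance in $\Delta_h$, define $\varphi(x)$ to be
\begin{itemize}
\item $a$, if $a=b$;
\item the head of the edge $ab$, if $d(a,b)=1$;
\item the unique common neighbor of $a$ and $b$, if $d(a,b)=2$;
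\item otherwise, a new vertex $m_{a,b}$ with parents $a$ and $b$, which depends only on the set $\{a,b\}$.
\end{itemize}
These rules are equivariant. The stabilizer of $m_{a,b}$ contains $\stab(a)\cap\stab(b)$ with index at most two, so lies in $\A$. New vertices are pairwise nonadjacent. A cycle of length at most four through exactly one of them would force $d(a,b)\le2$, and one through two of them would force them to have the same parents. So $\Delta_{h+1}$ has girth at least five. Let $\Gamma'$ be the last $\Delta_h$.

Every edge of $\Delta_h$ is the image of an edge of $\Gamma_h$. We claim that any two vertices of $\Gamma_h$ with the same image are joined in $\Gamma_h$ by a path with nullhomotopic image. Together these facts let us lift paths up to homotopy, which proves surjectivity.

Assume the claim for $h$, and let $x$ be as above. If $\varphi(x)\in\Delta_h$, go from $x$ to its parent over $a$, and then follow a lift of the edge or constant path from $a$ to $\varphi(x)$. This joins $x$, in the required way, to a vertex of $\Gamma_h$ with the same image. Two vertices mapping to $m_{a,b}$ are joined in the required way through their parents over $a$.
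\end{proof}

In a graph of girth at least five, a closed path of length at most five is either nullhomotopic or an embedded $5$--cycle. Hence, if $\pi_1(\Gamma)$ is normally generated by closed paths of length at most five, then $\Gamma'$ becomes a pentagon complex on attaching a pentagon for each one whose image is not nullhomotopic.

\subsection*{Resolving actions on trees}

An \emph{interval} in $\hat T$ is a closed arc, possibly a point, whose endpoints are vertices or ends. A \emph{direction} at a vertex $w$ is a component of $\hat T\setminus\{w\}$.

\begin{lemma}\label{resolve}
Let $\Gamma$ be a pentagon complex for $G$, and let $G$ act on an $\A$--tree $T$. For each vertex $w$ of $T$ there is a pentagon complex $\Gamma_w$ for $G_w$, and a map of graphs $\Gamma^1\to\Gamma_w^1$, depending equivariantly on $w$. The pentagons of $\Gamma_w$ are those pentagons of $\Gamma$ whose boundaries are not nullhomotopic in $\Gamma_w^1$. No pentagon belongs to two of the $\Gamma_w$.
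\end{lemma}

\begin{proof}
We first assign an interval $Y_x$ to each vertex $x$ of $\Gamma$, by induction on height and one orbit at a time. Let $I_x$ be the intersection of the intervals of the parents of $x$, or $\hat T$ if there are no parents.
\begin{enumerate}
\item[(a)] If $I_x$ is empty, let $Y_x$ be the bridge between the intervals of the two parents.
\item[(b)] If $\stab(x)$ fixes a vertex or an end in $I_x$, let $Y_x$ be such a point.
\item[(c)] Otherwise, let $Y_x$ be a $\stab(x)$--invariant line in $I_x$.
\end{enumerate}
The line in (c) exists. If $x$ has no parents this follows from smallness. Otherwise $I_x$ is an invariant interval, and an invariant interval other than a line contains a fixed vertex or end.

Call an edge of $\Gamma$ \emph{flat} if its tail falls under (c). The two ends of a flat edge are assigned the same line. Inspection of the three cases gives:
\begin{itemize}
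\item[(i)] The intervals of adjacent vertices meet. They share no edge of $T$ unless the edge joining the vertices is flat.
\item[(ii)] Suppose $w\in Y_x$. The number of directions at $w$ which meet $Y_x$, plus the number of nonflat edges from $x$ to parents whose intervals contain $w$, is at most two.
\end{itemize}

Fix $w$. Call $x$ \emph{inner} if $w\in Y_x$, and \emph{outer} otherwise. The interval of an outer vertex lies in one direction at $w$, and adjacent outer vertices have the same direction. Collapse all flat edges and all edges with both ends outer. Then identify any two outer vertices which have the same direction and a common inner neighbor, and merge multiple edges. These are collapses and folds, so the quotient map is surjective on fundamental groups.

Edges of the quotient between inner vertices keep their orientation. Edges between an inner and an outer vertex are directed toward the outer one. By (ii), an inner vertex obtained by collapsing flat edges has no inner parent. So the orientation is well defined, and directed paths grow in length by at most one. By (i), an inner vertex has an outer neighbor in a direction only if its interval meets that direction. It has at most one such neighbor in each direction, so by (ii) it has at most two parents.

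The stabilizer in $G_w$ of an outer vertex fixes an edge of $T$ at $w$. The stabilizer of an inner vertex obtained by collapsing flat edges preserves a line through $w$, so has a subgroup of index at most two fixing an edge. The other vertex stabilizers are subgroups of old ones. Thus the quotient is a frame for $G_w$. Apply Lemma~\ref{fold} and attach the surviving pentagons to obtain $\Gamma_w$.

Suppose a pentagon survives at two vertices $w\ne w'$. Then none of its sides is collapsed at either vertex. So no side $xy$ is flat, and $Y_x\cup Y_y$ contains both $w$ and $w'$. Let $f$ be an edge of $[w,w']$. By (i), exactly one of $Y_x$ and $Y_y$ contains $f$. Coloring the vertices of the pentagon according to whether their intervals contain $f$ gives a proper two-coloring of a $5$--cycle, which is impossible.
\end{proof}

\subsection*{Proof of Theorem~\ref{main}}

For (1), take the Cayley graph, delete loops and merge multiple edges. Its fundamental group is normally generated by the translates of at most $N$ triangles. Subdivide each edge by a vertex whose parents are its two ends, so that triangles become hexagons. For each of these relators and each $g\in G$, add a vertex whose parents are a corner of the corresponding triangle and the midpoint of the opposite side, choosing the corner equivariantly. This cuts the hexagon into two closed paths of length five. We obtain a frame with stabilizers of order at most two, and Lemma~\ref{fold} gives $c(G)\le2N$.

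For (2), a pentagon complex without pentagons is a tree. Conversely, a tree with vertex stabilizers in $\A$ becomes a frame when its edges are subdivided as above.

Part (3) follows from Lemma~\ref{resolve}. \qed

\section{Transfinite hierarchies}

In this section we prove Theorem~\ref{atoms}. Let $R\le G$ be indecomposable. Since $R\notin\A$, it fixes exactly one vertex in any $\A$--tree on which it acts. Let $A$ be generated by all indecomposable subgroups containing $R$. If $A$ acts on an $\A$--tree, each of these subgroups fixes the vertex fixed by $R$. So $A$ is indecomposable, and is the unique atom containing $R$. Theorem~\ref{main}(2) gives $c(A)\ge1$.

Let $\Gamma^{(0)}$ be a pentagon complex for $G$ with $c(G)<\infty$ orbits of pentagons. For each ordinal $\alpha$ we construct a $G$--complex $\Gamma^{(\alpha)}$ with the following properties.
\begin{itemize}
\item Each component is a pentagon complex for its stabilizer.
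\item Each component $\Delta$ has an \emph{ancestor} at every earlier stage, whose graph maps to that of $\Delta$. Ancestors and maps are compatible with each other and with $G$.
\item The pentagons of $\Delta$ are those pentagons of its ancestors whose boundaries are not nullhomotopic in $\Delta^1$. No pentagon lies in two components of one stage.
\item Each atom $A$ stabilizes a chosen component $\Delta^\alpha(A)$, whose ancestors are the $\Delta^\beta(A)$ for $\beta<\alpha$.
\end{itemize}

\subsubsection*{Successor stages}

Choose a component $\Delta$ in each orbit, with stabilizer $L$. If $L$ acts nontrivially on an $\A$--tree, choose one, and replace $\Delta$ by the complexes $\Delta_w$ of Lemma~\ref{resolve}. Otherwise keep $\Delta$. Extend equivariantly. An atom whose chosen component was $\Delta$ passes to the $\Delta_w$ for the vertex $w$ that it fixes.

\subsubsection*{Limit stages}

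Let $\lambda$ be a limit ordinal. Consider a sequence $(\Delta^\alpha)_{\alpha<\lambda}$ of components, each an ancestor of the later ones. We treat one such sequence in each $G$--orbit and extend equivariantly. Let $L$ be its stabilizer, let $\Delta$ be the direct limit of its graphs, and let $P$ be the set of pentagons which belong to every $\Delta^\alpha$.

Vertex stabilizers in $\Delta$ are directed unions of groups in $\A$, so lie in $\A$. A closed path in $\Delta$ comes from a closed path of the same length at some stage. It follows that $\Delta$ has girth at least five, and that $\pi_1(\Delta)$ is normally generated by the boundaries of the pentagons in $P$. These boundaries are embedded, since they are embedded at every stage.

An edge on no pentagon of $P$ therefore separates $\Delta$. Delete all such edges, attach the pentagons of $P$, and call the resulting components \emph{pieces}. The pieces are simply connected, and are the vertices of a tree whose edges are the deleted edges. After subdivision this is an $\A$--tree whose new vertices have stabilizers in $\A$, so each atom in $L$ stabilizes a unique piece. The graph $\Delta$ retracts onto the graph of each piece by collapsing everything else. The pieces will be the components of $\Gamma^{(\lambda)}$.

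It remains to orient their edges. Two pentagons of $P$ in the same $G$--orbit are in the same $L$--orbit, so $P/L$ is finite. Hence there is a cofinal set of $\alpha$ for which the sides of the pentagons in $P$ are oriented in one fixed way. Use this orientation in the limit.

Any finite configuration of these sides is already present in $\Delta^\alpha$ for large $\alpha$ in the cofinal set. Thus the orientation is well defined, and at most two edges leave each vertex. In $\Delta^\alpha$ the vertices of a directed path have distinct heights, so lie in distinct orbits. A directed path made of sides of pentagons therefore has at most $5c(G)$ vertices, and the same bound holds in the limit. So each piece is a pentagon complex for its stabilizer.

\subsubsection*{End of the proof}

Let $L_\alpha$ be the stabilizer of $\Delta^\alpha(A)$. These groups contain $A$ and decrease with $\alpha$. The inclusion $L_{\alpha+1}\le L_\alpha$ is proper unless $L_\alpha$ is indecomposable, and in that case $L_\alpha=A$. So, once $\alpha$ is infinite and has cardinality greater than $|G|$, every atom $A$ is the full stabilizer of $\Delta^\alpha(A)$.

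Nonconjugate atoms then stabilize components in different orbits. These components use disjoint sets of orbits of pentagons, which gives $\sum_i c(A_i)\le c(G)$. \qed

\section{Triangle complexes}\label{triangles}

We turn to Theorem~\ref{height}. Here ends are available, and we return to the triangles of \cite{DP,LT}.

Call a finitely generated subgroup of $H$ \emph{good} if it has a finite slender hierarchy whose terminal groups are slender or in $\E$, and \emph{bad} otherwise. If a finitely generated group acts on a tree with slender edge stabilizers, its vertex stabilizers are finitely generated. If they are all good then so is the group, as one sees by passing to a minimal subtree.

\begin{definition}
A \emph{triangle complex} for $G$ is a simply connected $G$--complex with slender vertex stabilizers and no loops, whose two-cells are triangles permuted freely by $G$. Multiple edges and inversions of edges are allowed.
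\end{definition}

If loops or two-cells with fewer than three sides appear, we \emph{reduce}: collapse the loops, identify the two sides of each bigon, and discard the degenerate cells. This preserves simple connectivity. We never identify edges merely because they have the same endpoints.

A \emph{block} is a maximal connected subcomplex with no cut vertex of its own. A triangle complex retracts onto each block, and $G$ acts on the bipartite tree of blocks and cut vertices. A block is either a single edge, or has connected links and every edge in a triangle.

Suppose that $H$ is bad. It has a triangle complex with finitely many orbits of triangles, namely a reduced Cayley complex. Let $N$ be least such that some bad subgroup has a triangle complex with $N$ orbits of triangles. Then $N\ge1$. Some block of this complex has bad stabilizer, and so still has $N$ orbits. Call the block $X_0$ and its stabilizer $G_0$.

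\subsection*{Passing to a vertex group}

Suppose that $X_n$ has been constructed, and is a block with $N$ orbits of triangles under a bad group $G_n$. Choose a nontrivial orientable $G_n$--tree $T$ with slender edge stabilizers. We define a tree $T_n$ and an equivariant map $\rho\colon X_n^0\to\hat T_n$.

\subsubsection*{Hyperbolic steps: some vertex stabilizer is not elliptic in $T$}

Put $T_n=T$. By orientability we can equivariantly choose one end of each line that is translated by an element of $G_n$. Send a vertex with elliptic stabilizer to a fixed vertex of $T$. Send any other vertex to the chosen end of its axis.

\subsubsection*{Elliptic steps: every vertex stabilizer is elliptic in $T$}

Map $X_n$ equivariantly to $T$, sending edges to geodesics and triangles to tripods. The components of the preimages of midpoints of edges are tracks \cite{Du}. Let $T_n$ be the tree dual to them, and let $\rho(v)$ be the complementary region containing $v$. Since $T_n$ maps equivariantly to $T$, it is nontrivial and has slender edge stabilizers.

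\medskip
In either case, let $w$ be a vertex of $T_n$. Collapse every edge of $X_n$ whose endpoints are sent by $\rho$ into a common direction at $w$, and reduce. The result $X_w$ is a triangle complex for the stabilizer $G_w$, because the stabilizer of a collapsed subgraph fixes an edge of $T_n$.

A triangle survives in $X_w$ exactly when $w$ is the median of the images of its vertices. We then call $w$ its \emph{center}. Some $G_w$ is bad, so by minimality $X_w$ has $N$ orbits of triangles. Thus every triangle has a center, and all centers lie in one orbit. Let $X_{n+1}$ be a block of $X_w$ with bad stabilizer $G_{n+1}$. It too has $N$ orbits of triangles.

Since every triangle has a center, no edge has both endpoints sent to the same end. In particular:
\begin{equation}\label{edge}
\text{a subgroup fixing both endpoints of an edge of $X_n$ is elliptic in $T_n$.}
\end{equation}
Otherwise both endpoint stabilizers would have its axis, and both endpoints would be sent to the chosen end.

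\section{Vertex stabilizers become elliptic}

The aim of this section is to show that only finitely many steps are hyperbolic.

Let $\bar X_n=G_0\times_{G_n}X_n$, a disjoint union of copies of $X_n$. All the $\bar X_n$ have the same $G_0$--set of triangles. Two triangles belong to the same \emph{class} if they lie in the same component of $\bar X_n$ for every $n$. Triangles in one class have the same center at every step.

A \emph{flag} $\phi$ is a triangle together with an ordered pair of its vertices. It determines an oriented edge $\phi_n$ of $\bar X_n$. There are $6N$ orbits of flags.

Write $\phi\approx_n\psi$ if, for some $g\in G_0$, the flags $g\phi$ and $\psi$ are in the same class and $(g\phi)_n=\psi_n$. This relation depends only on the orbits of $\phi$ and $\psi$, and it implies $\phi\approx_{n+1}\psi$.

Call $\phi$ \emph{settled} at time $n$ if all triangles on $\phi_n$ are in one class. At their common center none of these triangles becomes a bigon, so $\phi_n$ is not identified with another edge there. Hence $\phi$ is still settled at time $n+1$.

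Both notions are monotone, and concern a finite set of orbits. After discarding finitely many steps we may therefore assume:
\begin{equation}\label{stable}
\text{neither $\approx_n$ nor the set of settled flags depends on $n$.}
\end{equation}
This replaces the stabilization of pairs of triangles in \cite{LT}, which is where the chain condition was used. Edge stabilizers may continue to grow.

The next lemma is a version of the push-forward of cones in \cite{LT}.

\begin{lemma}\label{cone}
Let $\gamma$ be a closed path of positive length in the link of a vertex $v$ of $X_n$. There is a class $W$ meeting $\gamma$ such that, for all large $m$, the corners of $\gamma$ belonging to $W$ form a closed path in a link of $\bar X_m$, in their original cyclic order.

The center of $W$ in $T_n$ is the point nearest to $\rho(v)$ in the convex hull of the points $\rho(u)$, where $u$ runs over the neighbors of $v$ along $\gamma$.
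\end{lemma}

\begin{proof}
Let $w$ be that nearest point. It is a vertex, since no two adjacent vertices are sent to the same end. None of the edges $vu$ is collapsed in $X_w$. So each triangle of $\gamma$ either survives, or becomes a bigon identifying its two edges at $v$. At least one survives, since otherwise all $\rho(u)$ would lie in one direction at $w$.

The survivors form a closed path in a link of $X_w$, and so lie in one block. Repeat the argument at each later step. The set of survivors decreases and is never empty, so is eventually constant. It then consists of all the triangles of $\gamma$ in one class.
\end{proof}

\subsection*{The link of a hyperbolic vertex}

Suppose that $v$ is a vertex of $X_n$ whose stabilizer is not elliptic in $T_n$. Identify the vertices of its axis with $\Z$, so that $\rho(v)=+\infty$. Let $K$ be the kernel of the action of $\stab(v)$ on the axis. It contains every elliptic element of $\stab(v)$. Let $z$ generate $\stab(v)$ modulo $K$ and translate in the positive direction.

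Let $L$ be the link of $v$. Its vertices are the oriented edges leaving $v$, and its edges are the corners of triangles at $v$. For a vertex $a$ of $L$, let $p(a)\in\Z\cup\{-\infty\}$ be the projection to the axis of the $\rho$--image of the far endpoint of $a$. Adjacent vertices of $L$ do not both have $p=-\infty$. By \eqref{edge} the stabilizers of vertices of $L$ lie in $K$, so $L/K$ is locally finite.

The graph $L$ is connected and cocompact, and $K$ is finitely generated. So there is a connected $K$--invariant subgraph $F$, finite modulo $K$, such that $F$ meets $zF$ and the $z^iF$ cover $L$. For $w\in\Z$, let $D_w$ be the component of the subgraph spanned by $\{p<w\}$ which contains $z^iF$ for all sufficiently negative $i$. It is $K$--invariant and contains an edge.

For large $i$, each vertex of $z^iF$ either has $p\ge w$, or has $p=-\infty$ and only neighbors with $p\ge w$. Thus $z^iF$ is disjoint from $D_w$. It follows that $p$ is unbounded above on exactly one component of $L\setminus D_w$.

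An \emph{exit} from $D_w$ is an edge of $L$ joining a vertex $a\in D_w$ to a vertex $b\notin D_w$. The center of its triangle is the point $p(b)\ge w$ of the axis. Call two exits \emph{equivalent} if an element of $K$ carries the vertex $a$ and the class of the first to those of the second. Equivalent exits have the same center.

\begin{lemma}\label{ear}
Exits leading into the same component of $L\setminus D_w$ are equivalent.
\end{lemma}

\begin{proof}
Suppose not. Choose a shortest path $\gamma$ in $L$ which has its ends in $D_w$, has no interior vertex in $D_w$, and begins and ends with inequivalent exits. Close it up by a path in $D_w$, and let $W$ be the class given by Lemma~\ref{cone}. Its center is the point of the axis at the maximum of $p$ on $\gamma$, which is at least $w$. So no edge of $D_w$ belongs to $W$.

Let $\alpha_1,\dots,\alpha_r$ be the maximal subpaths of $\gamma$ belonging to $W$, indexed cyclically. The last flag of $\alpha_i$ and the first flag of $\alpha_{i+1}$ eventually lie on the same oriented edge. By \eqref{stable} they are related by $\approx_n$. So some $k\in G_0$ preserves $W$ and carries the terminal vertex of $\alpha_i$ to the initial vertex of $\alpha_{i+1}$. This element fixes $v$ and the center of $W$, so it lies in $K$.

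If $r\ge2$, delete the part of $\gamma$ between $\alpha_1$ and $\alpha_2$, and translate the remainder by $k^{-1}$. The result is a shorter path of the same kind, a contradiction.

If $r=1$, the two ends of $\alpha_1$ differ by an element of $K$ preserving $W$. If either end is in $D_w$ then both are, so $\alpha_1=\gamma$ and the two exits are equivalent. Otherwise we delete $\alpha_1$ and shorten $\gamma$ as before. Each case is a contradiction.
\end{proof}

\subsection*{Sliding}

The proof of the next lemma uses an equivariant form of Whitehead's cut vertex move \cite{Wh}.

\begin{lemma}\label{slide}
For every $w$, the graph $L\setminus D_w$ is connected.
\end{lemma}

\begin{proof}
Otherwise $p$ is bounded above on some component $C$. Increase $w$ to the maximum of $p$ on $C$. Put $D=D_w$, and let $B$ be the set of vertices of $KC$ which are not in $D$. Then $B$ is nonempty and $K$--invariant, $p\le w$ on $B$, and every neighbor of $B$ lies in $B\cup D$. There is an exit from $D$ into $B$, and its center is $w$. In particular $G_w$ is bad.

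In $X_w$ the oriented edges belonging to $D$ are all identified, giving an oriented edge $e$. Let $\bar B$ be the image of $B$. A triangle on an edge of $B$ either survives in $X_w$, or becomes a bigon identifying that edge with another edge of $B$. So the edges of $B$ are identified only with each other. We record three consequences.
\begin{enumerate}
\item[(a)] At a corner of $X_w$ with one outgoing edge in $\bar B$, the other outgoing edge is in $\bar B$ or is $e$.
\item[(b)] If $g\in G_w$ and $g\bar B$ meets $\bar B$, then $g$ fixes $v$ and $w$. Hence $g\in K$ and $ge=e$.
\item[(c)] No $G_w$--translate of $e$ or of its reverse lies in $\bar B$.
\end{enumerate}
To see (c), suppose first that $ge\in\bar B$. Then $gD\subset B$ and $g$ fixes $v$, so $g\in K$. This is impossible, since $K$ preserves $D$. If instead $g$ takes the reverse of $e$ into $\bar B$, it sends the far endpoint of every edge in $D$ to $v$. But two adjacent vertices of $D$ have distinct far endpoints.

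For each $g\in G_w$, slide the initial end of every edge of $g\bar B$ along $ge$ to the other end of $ge$. By (b) and (c) this is a well-defined equivariant homotopy equivalence of graphs. Attach the triangles along the image paths, after canceling backtracks.

Call a corner \emph{mixed} if its outgoing edges are $ge$ and an edge of $g\bar B$, for some $g$. There is at least one mixed corner. By (a), the only changes in length come from mixed corners. Each of them inserts the inverse of the side $ge$ next to that side. Consequently a side of a triangle which is a translate of $e$ is unchanged, deleted or reversed, according as it plays the role of $ge$ at none, one or both of its ends.

If some side is deleted, reduction gives a triangle complex for $G_w$ with fewer than $N$ orbits of triangles. This contradicts minimality.

Otherwise, every side which plays this role at one end does so at both. In that case slide the edges only as far as the midpoint of $ge$. The sides in question now disappear, and no boundary path passes between a slid edge and a half of $ge$. Detach the slid edges from each midpoint, leaving them joined at a new vertex, and connect this vertex to the midpoint by an arc.

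The resulting space is simply connected, and no two-cell runs over the new arcs. These arcs are therefore the edges of a $G_w$--tree with slender edge stabilizers. Its vertices are the components left when the arcs are removed. After reduction, each component is a triangle complex for its stabilizer with fewer than $N$ orbits of triangles. So all the vertex groups are good, and $G_w$ is good. This is again a contradiction.
\end{proof}

\begin{lemma}\label{nohyp}
Under assumption \eqref{stable}, no step is hyperbolic.
\end{lemma}

\begin{proof}
Suppose $v$ is as above. By Lemmas~\ref{ear} and~\ref{slide}, all exits from $D_w$ are equivalent. Increasing $w$ to their common center does not change $D_w$, so assume that their center is $w$.

In $X_w$, the oriented edges belonging to $D_w$ are identified to one edge $e$. No other edge is identified with them, since all exits survive. Thus the triangles on $e$ are exactly those of the exits. The group $K$ fixes $e$ and permutes their classes transitively.

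We claim that these triangles form part of a single class. Suppose that at time $m>n$ they are still exactly the triangles on an oriented edge fixed by $K$. By \eqref{edge}, $K$ is elliptic in the tree used at that step. It fixes the $\rho$--images of the two endpoints, so it fixes the geodesic between them pointwise. The centers of the triangles lie on this geodesic. By transitivity on classes, the centers coincide. So the edge passes to time $m+1$ with the same triangles, and the claim follows by induction.

Now take an exit, and its flag along the vertex $a\in D_w$. This flag is settled at time $n+1$. It is not settled at time $n$, because $a$ also lies on an edge of $D_w$, whose triangle is not centered at $w$. This contradicts \eqref{stable}.
\end{proof}

\section{Strong accessibility}

\subsection*{Proof of Theorem~\ref{height}}

By Lemma~\ref{nohyp} we may assume that every step is elliptic. For a finitely generated group acting on a complex $X$, let $\beta(X)$ be the dimension of the space of homomorphisms to $\Z/2$ which vanish on all vertex stabilizers. This is finite. We show that $\beta(X_{n+1})<\beta(X_n)$ for every $n$, which is absurd. The idea of using a Betti number for these steps is from \cite{DP}.

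The tracks cut each triangle into corner pieces, rectangles, and one central piece. The regions containing central pieces are the centers, and they form one orbit $G_nw$ in $T_n$. Consider any other region. If it contains a vertex of $X_n$, it is a cone on the connected link of that vertex, and so is a leaf of $T_n$. If it contains no vertex, it is a union of rectangles forming an interval bundle over a connected graph, and so has valence at most two.

Take the convex hull of $G_nw$ and erase its vertices outside this orbit, all of which have valence two. We obtain a tree $S$ on which $G_n$ acts vertex-transitively, possibly with inversions. It has an edge, since $T_n$ is nontrivial. Hence
\[\varepsilon(g)=d_S(w,gw)\bmod 2\]
is a nonzero homomorphism $G_n\to\Z/2$ which vanishes on $G_w$.

A vertex of $X_n$ lies either in a center, or in a leaf joined to a center by an unbranched path. Its stabilizer is therefore conjugate to the stabilizer of a vertex in the region $w$, or into the stabilizer of an edge of $T_n$ at $w$. Both kinds of group fix vertices of $X_w$. For the second kind, the edges crossing the corresponding track have their far endpoints in one collapsed subgraph. In particular, $\varepsilon$ vanishes on all vertex stabilizers of $X_n$.

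Let $\theta\colon G_w\to\Z/2$ vanish on the vertex stabilizers of $X_w$. It vanishes on the edge groups at $w$, so it extends over the graph of groups $T_n/G_n$ by zero on the other vertex groups and the stable letters. The extension vanishes on the vertex stabilizers of $X_n$. Together with $\varepsilon$, this gives $\beta(X_n)\ge\beta(X_w)+1$. The same extension argument in the tree of blocks gives $\beta(X_w)\ge\beta(X_{n+1})$.

This contradiction shows that $H$ is good. \qed

\subsection*{Slender JSJ hierarchies}

We use the following comparison, which is part of the proof of \cite[Corollary~2.6]{LT} and is stated as a lemma in \cite[\S1]{Hi}. Let $\HH$ be a slender JSJ hierarchy of $H$. If $H$ has a finite slender hierarchy of height $h$ whose terminal groups are slender or elliptic at every level of $\HH$, then $\HH$ is finite, of height at most $h+1$.

\begin{proof}[Proof of Corollary~\ref{jsj}]
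Every action of a subgroup of $H$ on a tree with slender edge stabilizers is orientable. So Theorem~\ref{height} applies, with $\E$ the collection of subgroups having no such nontrivial action. These subgroups are elliptic at every level of $\HH$, and the comparison finishes the proof.
\end{proof}

\subsection*{Linear groups}

A subgroup of $\mathrm{GL}_d(\mathbb C)$ is \emph{neat} if the eigenvalues of each of its elements generate a torsion-free multiplicative group. Every finitely generated subgroup of $\mathrm{GL}_d(\mathbb C)$ has a neat subgroup of finite index \cite[Theorem~6.11]{Ra}.

\begin{proof}[Proof of Corollary~\ref{linear}]
A finitely generated linear group in characteristic zero embeds in some $\mathrm{GL}_d(\mathbb C)$. By Corollary~\ref{jsj} it suffices to show that a neat slender group $E$ does not map onto $D_\infty$.

Each element of $E$ generates a subgroup with connected Zariski closure, so the closure of $E$ is connected. By the Tits alternative \cite{Ti}, $E$ is virtually solvable, and so its closure is solvable. By the Lie--Kolchin theorem, $U=[E,E]$ is unipotent. It is finitely generated because $E$ is slender.

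Suppose $E$ maps onto $D_\infty$. Then $U$ maps onto an infinite cyclic group which is inverted by conjugation by some $k\in E$. So $-1$ is an eigenvalue of $k$ on $U^{\mathrm{ab}}\otimes\mathbb Q$. This space is the abelianization of the rational Lie algebra spanned by $\log U$. Hence conjugation by $k$ negates a nonzero matrix, and $-1$ is a ratio of two eigenvalues of $k$. This contradicts neatness.
\end{proof}

\end{document}
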